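# The sharp dimension–approximation trade-off for sketching Schatten norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many linear measurements are needed to approximate the Schatten-$p$ norm of an $n\times n$ matrix within a factor $D$, for all $0<p<2$ and all $D\ge1+\varepsilon$. The linear map and the decoder are arbitrary. For the nuclear norm the answer is $\Theta\big(n^2/(D^4\log^2(n/D^2))\big)$ when $D\le\sqrt{n/2}$. For non-even $p>2$ we determine the whole trade-off up to logarithmic factors, and up to constants in a polynomial range of $D$. At fixed accuracy, the answer for every non-even $p$ is $\Theta\big(n^2/(\log n)^{\min(2p,4)}\big)$.

## 1. Introduction

Let $\|A\|_p=(\sum_i\sigma_i(A)^p)^{1/p}$. Let $k_p(n,D)$ be the least $k$ for which there is a random linear map $L:\mathbb R^{n\times n}\to\mathbb R^k$ and a measurable decoder, which sees the randomness, with the following property. For every fixed $A$, the decoder's output on $LA$ lies in $[\|A\|_p,\,D\|A\|_p]$ with probability at least $2/3$.

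### Previous results

Li and Woodruff [1] determined, up to logarithmic factors, the distortion of embeddings of the form $A\mapsto RAS$ between Schatten classes. For $p\ge1$, $p\neq2$, their upper bound gives
$$k_p(n,D)=\tilde O\big(1+n^2/D^{4p/|p-2|}\big).$$
For the nuclear norm this is their $\tilde O(n^2/D^4)$ trade-off. Their lower bounds apply only when the map has this bilinear form and the decoder is itself a Schatten norm.

For general sketches at fixed accuracy, the answer is $\Theta(n^{2-4/p})$ for even $p$ [2, 3]. For $p=1$, Li, Nguyễn and Woodruff [2] proved an $\Omega(n)$ lower bound. The best bounds for non-even $p$ are due to Yang [4]. For fixed $D>1$,
$$\frac{n^2}{(\log n)^{A_{p,D}}}\le k_p(n,D)\lesssim\frac{n^2}{(\log n)^{c_p}} .$$
Here $A_{p,D}$ is a finite constant, $c_p=p/8$ for $p<2$, and $c_p=1/p^2$ for $p>2$. For $p=1$, Yang's upper bound is $O(n^2(\log\log n)^2/\log n)$. These results determine neither the logarithmic factor nor the dependence on $D$.

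### New results

Fix $\varepsilon>0$ and $p>0$, not an even integer. Throughout,
$$s=p/2,\qquad j=\lfloor s\rfloor,\qquad\theta=s-j\in(0,1).$$
Implied constants depend only on $p$, $\varepsilon$ and the parameter $\beta$ below.

**Theorem 1.** Let $0<p<2$. For all $n\ge2$ and $D\ge1+\varepsilon$,
$$k_p(n,D)\asymp\frac{N^2}{(\log N)^{2p}},\qquad N=\max\{2,\ nD^{-2p/(2-p)}\}.$$

**Theorem 2.** Let $p>2$, $n\ge2$ and $D\ge1+\varepsilon$. Put
$$N_1=nD^{-\frac p{\theta(1-\theta)}},\qquad N_2=(n^jD^{-p/\theta})^{\frac1{j+1}},\qquad N_3=n^{1-2/p}D^{-2},$$
and $N=\max\{2,N_1,N_2,N_3\}$.

(a) $N^2/\log^6n\lesssim k_p(n,D)\lesssim N^2$.

(b) Fix $\beta>\max\{1/2,\,1-2/p\}$. If $N_1\ge n^\beta$, then $k_p(n,D)\asymp N_1^2/\log^4n$.

Three consequences follow.

- For fixed $D>1$, $k_p(n,D)\asymp n^2/(\log n)^{\min(2p,4)}$. This closes the gap in [4] for every non-even $p$.
- For $1\le p<2$, the polynomial trade-off of [1] is optimal among all oblivious linear maps and all decoders. In particular, it cannot be improved by changing the target normed space.
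- For non-even $p>2$, the trade-off of [1] can be beaten polynomially with a better decoder. For example, $k_3(n,D)=\tilde\Theta(1+n^2/D^{24}+n/D^6)$, whereas [1] gives $\tilde O(1+n^2/D^{12})$.

As in [3, 4], $k_p$ counts real measurements. We make no claim about bit complexity.

### Methods

Pairing moment matching with polynomial approximation is a standard approach to nonsmooth functionals [5, 6]. Versions of it have been used for spectra in [2, 4, 7]. Lemma 3 extends the second-moment argument of [3]. Lemma 6 is a finite-sample form of the Marchenko–Pastur equation, proved by the usual leave-one-out method [8].

The main new tool is Lemma 4. It shows that a random matrix of rank $O(\sqrt k)$ hides moment-matched perturbations from any $k$ measurements, however large $n$ is. The upper bounds use the Gaussian sketch of [1] with a new decoder, which estimates a resolvent trace and then extrapolates it.

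### Notation

We write $\|\cdot\|$ for the operator norm of a matrix and for the total variation norm of a signed measure. We write $|\cdot|$ for the Euclidean or Frobenius norm. A Gaussian matrix or vector has i.i.d. $N(0,1)$ entries unless stated otherwise.

We freely use Gaussian concentration, the Gaussian Poincaré inequality, and the following fact [9, Corollary 5.35]. For $l\le n$, the singular values of an $n\times l$ Gaussian matrix lie within $\sqrt l+u$ of $\sqrt n$ with probability at least $1-2e^{-u^2/2}$.

## 2. Hiding a rank-one matrix

Set $r=1/40$ and let $0<\tau\le1/2$. Call a finitely supported signed measure $w$ *$(K,\tau)$-balanced* if it is supported on $[-\tau r,\tau r]$ and annihilates all polynomials of degree less than $K$. For such $w$ and any entire function $\mathcal K$ on $\mathbb C^2$, Cauchy's bound on Taylor coefficients gives
$$\Big|\iint\mathcal K\,dw\,dw\Big|\le4\tau^{2K}\|w\|^2\max_{|\sigma|,|\sigma'|\le r}|\mathcal K(\sigma,\sigma')|.\tag{1}$$

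Fix a linear map $L$ of rank at most $k$, where $k\geq 1$. We may always assume that its rows are orthonormal. For a random $n\times n$ matrix $B$ and independent Gaussian vectors $g,h$, define
$$\delta(B,w)=\Big\|\int\mathrm{Law}\big(L(B+\sigma gh^T)\big)\,dw(\sigma)\Big\|.$$
In both lemmas below, $w$ is $(K,\tau)$-balanced.

**Lemma 3 (Gaussian mask).** Let $m=C\min\{\sqrt k\log n,\sqrt{k+n\log n}\}$, with $C$ a large absolute constant. Let $B=\sqrt m\,Z$ with $Z$ Gaussian. Then $\delta(B,w)\lesssim\|w\|(\tau^K+n^{-2})$.

*Proof.* Put $\phi(g)=(\mathbb E_h|L(gh^T)|^2)^{1/2}$. Then $\mathbb E\phi^2\le k$, and $\phi$ is $\sqrt{\min(k,n)}$-Lipschitz. The map $h\mapsto|L(gh^T)|$ is $\min(\phi(g),|g|)$-Lipschitz. By Gaussian concentration, $|L(gh^T)|\le m$ with probability $1-O(n^{-2})$. Restrict to this event, at cost $O(n^{-2}\|w\|)$.

Given $(g,h,\sigma)$ and $(g',h',\sigma')$, take the two likelihood ratios with respect to $N(0,mI)$. Their inner product in $L^2(N(0,mI))$ is $\exp(\sigma\sigma'g'^TMh')$, where $M=L^*L(gh^T)/m$ satisfies $|M|\le1$. Moreover,
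$$\mathbb E_{g',h'}e^{r^2|g'^TMh'|}\le2\det(I-r^4M^TM)^{-1/2}\le3.$$
Bound the $L^1$ norm of the signed mixture by its $L^2$ norm, and apply (1). ∎

**Lemma 4 (low-rank mask).** Let $m\ge40\sqrt k$ be an integer. Let $B=m^{-1/2}GWH^T$, where $G,H\in\mathbb R^{n\times(m-1)}$ and $W\in\mathbb R^{(m-1)\times(m-1)}$ are independent Gaussian matrices. Then
$$\delta(B,w)\lesssim\|w\|(\tau^K+e^{-m/1600}).$$

*Proof.* **Step 1: reduction to dimension $m$.** We have
$$B+\sigma gh^T=m^{-1/2}\,[G,g]\,(W\oplus\sigma\sqrt m)\,[H,h]^T.$$
Multiplying the middle factor on both sides by independent Haar orthogonal matrices does not change the law of this product. Do so, and condition on the two outer factors. It then suffices to treat a map $L$ on $\mathbb R^{m\times m}$ with at most $k$ orthonormal rows, applied to
$$X_\sigma=(I-uu^T)Z(I-vv^T)+\sigma\sqrt m\,uv^T .$$
Here $Z$ is an $m\times m$ Gaussian matrix and $u,v$ are uniform unit vectors, all independent.

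Write $\omega=(u,v)$ and $E=uv^T$. Let $P$ be the orthogonal projection of $\mathbb R^{m\times m}$ onto $\mathcal T=\{ua^T+bv^T:a,b\in\mathbb R^m\}$. Then $X_\sigma=(I-P)Z+y$, where $y=\sigma\sqrt m\,E\in\mathcal T$. Primes will refer to an independent copy $\omega'$.

Replace the observation by $\rho LX_\sigma+\sqrt{1-\rho^2}\,\xi$, with $\xi$ Gaussian and $0<\rho<1$. Our bound will be uniform in $\rho$. This suffices, because total variation is lower semicontinuous under weak convergence. Put $\Pi=\rho^2L^*L$.

**Step 2: exponential moments.** Let $\Gamma_1\succeq0$ be an $m\times m$ matrix with $\|\Gamma_1\|\le m/4$. For Gaussian $g\in\mathbb R^m$, Jensen's inequality in the radial variable gives
$$\mathbb Ee^{u^T\Gamma_1u}\le\mathbb Ee^{g^T\Gamma_1g/m}\le e^{2\operatorname{tr}\Gamma_1/m}.$$
Now let $\Gamma\succeq0$ be an operator on $\mathbb R^{m\times m}$. We have $P\preceq uu^T\otimes I+I\otimes vv^T$. Applying the last bound to the two partial traces of $\Gamma$ gives
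$$\mathbb Ee^{\operatorname{tr}(P\Gamma)}\le e^{4\operatorname{tr}\Gamma/m}\qquad\text{if }\|\Gamma\|\le\tfrac14\text{ or }\operatorname{tr}\Gamma\le\tfrac m4.\tag{2}$$

Call $\omega$ *typical* if $\operatorname{tr}(P\Pi)\le m/200$. By (2) with $\Gamma=\Pi/4$, the atypical $\omega$ have probability at most $e^{k/m-m/800}\le e^{-m/1600}$. Discard them, at cost $\|w\|e^{-m/1600}$.

**Step 3: the kernel.** The vector $Y=\rho LZ+\sqrt{1-\rho^2}\,\xi$ is standard Gaussian. Given $\omega$, our observation has the law of $Y$ conditioned on $PZ=y$. By Bayes' formula, its likelihood ratio is $\pi(y\mid Y)/\pi(y)$, where $\pi$ denotes the density of $PZ$ on $\mathcal T$.

Fix $\omega,\omega'$, and let $Z'$ be a copy of $Z$ that is conditionally independent of $Z$ given $Y$. The inner product $\mathcal K$ of the two likelihood ratios equals the joint density of $(PZ,P'Z')$ at $(y,y')$, divided by the product of the marginal densities. These two vectors are jointly Gaussian. Their cross-covariance is $Q=P\Pi P'$, since $\mathbb E[Z\mid Y]=\rho L^*Y$. In singular bases of $Q$, with singular values $q_i<1$,
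$$\mathcal K(\sigma,\sigma')=\prod_i(1-q_i^2)^{-1/2}\,\exp\sum_i\frac{2q_iy_iy_i'-q_i^2(y_i^2+y_i'^2)}{2(1-q_i^2)}.\tag{3}$$
Since the $L^1$ norm is at most the $L^2$ norm, it remains to show that
$$\mathbb E\Big[\mathbf 1_{\omega\text{ typical}}\Big|\iint\mathcal K\,dw\,dw\Big|\Big]\lesssim\|w\|^2(\tau^{2K}+e^{-m/10}).\tag{4}$$

**Step 4: keeping $\|Q\|$ away from $1$.** Fix a typical $\omega$. Let $\mathcal T_0\subseteq\mathcal T$ be spanned by the eigenvectors of $P\Pi P$ with eigenvalue greater than $1/2$. Then $d=\dim\mathcal T_0\le m/100$. Matrices in $\mathcal T$ have rank at most $2$. So there are subspaces $U,V\subseteq\mathbb R^m$ of dimension $2d$ with $\mathcal T_0\subseteq U\otimes V$. Put
$$\alpha=\operatorname{dist}(u',U)\operatorname{dist}(v',V).$$
For $x\in U$ we have $|(I-u'u'^T)x|\ge\operatorname{dist}(u',U)|x|$, and likewise for $V$. Hence $|(I-P')M_0|\ge\alpha|M_0|$ for every $M_0\in\mathcal T_0$.

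Write $\gamma^2=1-\|Q\|^2$, and choose a unit $M\in\mathcal T$ with $|P'\Pi M|=\|Q\|$. Then
$$\langle M,(I-\Pi)M\rangle\le1-|\Pi M|^2\le\gamma^2.$$
If $M_0$ is the projection of $M$ onto $\mathcal T_0$, it follows that
$$|M-M_0|\le\sqrt2\gamma,\qquad|M-\Pi M|\le\gamma,\qquad|(I-P')\Pi M|\le\gamma .$$
Thus $\alpha(1-\sqrt2\gamma)\le(2+\sqrt2)\gamma$, and so $\alpha\le5\gamma$.

By convexity, $-\log(1-x)\le2x\log(25/\alpha^2)$ on $[0,1-\alpha^2/25]$. We obtain
$$1-\|Q\|^2\ge\frac{\alpha^2}{25},\qquad\prod_i(1-q_i^2)^{-1/2}\le\Big(\frac{25}{\alpha^2}\Big)^{|Q|^2}.\tag{5}$$
Also $|Q|^2=\operatorname{tr}(P'\Pi P\Pi)\le\operatorname{tr}(\Pi P\Pi)\le m/200$.

**Step 5: pairs with $\alpha<1/2$.** The variable $\operatorname{dist}(u',U)^2$ has law $\mathrm{Beta}(m/2-d,d)$, or equals $1$ if $d=0$. Therefore
$$\mathbb E\operatorname{dist}(u',U)^{-m/4}=\prod_{i=1}^d\frac{m/2-i}{3m/8-i}\le2^d,$$
and $\mathbb E\alpha^{-m/4}\le2^{m/50}$. For $\sigma,\sigma'$ in the support of $w$, the exponent in (3) is at most $(|y|^2+|y'|^2)/4\le r^2m/8$. By (5), these pairs contribute at most
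$$\|w\|^2e^{r^2m/8}\,5^{m/100}\,2^{-(1/4-1/100)m}\,2^{m/50}\le\|w\|^2e^{-m/10}$$
to (4).

**Step 6: pairs with $\alpha\ge1/2$.** Use (5) and the identity $q/(1-q^2)=q+q^3/(1-q^2)$ in (3). For complex $|\sigma|,|\sigma'|\le r$ this gives
$$|\mathcal K|\le\exp\Big(5|Q|^2+\tfrac m{16}|P'\Pi E|^2+\tfrac m{16}|P\Pi E'|^2+r^2m|\langle E,\Pi E'\rangle|\Big).$$
The right side is a product of four factors. Each has bounded fourth moment on the event that $\omega$ is typical:

- For the first, apply (2) to $\omega'$ with $\Gamma=20\Pi P\Pi$, whose trace is at most $m/10$.
- For the second and third, apply (2) with a rank-one $\Gamma$ of trace at most $m/4$.
- For the fourth, use $\mathbb Ee^{\langle u,x\rangle}\le e^{|x|^2/(2m)}$. This bounds the fourth moment by $2\mathbb E\exp(8r^4m|(\Pi E')v|^2)$, which is $O(1)$ by Step 2.

By Hölder's inequality and (1), these pairs contribute $O(\tau^{2K}\|w\|^2)$. This proves (4). ∎

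## 3. Lower bounds

### 3.1 The hard distributions

**Lemma 5.** Let $K\ge1$, $a>0$, $0<b\le1/4$ and $2ja\le b$. There is a signed measure $w$ on
$$\{0,a,\dots,ja\}\cup\{b,\tfrac12\}\cup\{1,4,\dots,K^2\}$$
that annihilates polynomials of degree at most $K$ and satisfies
$$\|w\|\asymp a^{-j}b^{-1},\qquad w(b)\asymp b^{-j-1},\qquad\sum_{z\ge1/2}z^s|w(z)|\lesssim1 .$$
In particular $w(b)>0$. When $j=0$, the parameter $a$ plays no role.

*Proof.* Take the divided-difference weights $w(z)=\pm K!^2/\prod_{z'\ne z}(z-z')$, where the product is over the other nodes. Choose the common sign so that $w(b)>0$. These weights annihilate polynomials of degree at most $K+j+1$.

For $0\le z\le1/2$ we have $\prod_{l\le K}(1-z/l^2)\asymp1$. Hence $|w(ia)|\asymp a^{-j}b^{-1}$ for $0\le i\le j$, and $w(b)\asymp b^{-j-1}$, and $|w(1/2)|\asymp1$.

For $1\le l\le K$,
$$\prod_{0\le i\le K,\ i\ne l}|l^2-i^2|=\tfrac12(K-l)!\,(K+l)!\ge\tfrac12K!^2 .$$
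The other $j+2$ nodes are at distance at least $l^2/2$ from $l^2$. So $|w(l^2)|\lesssim l^{-2j-4}$. The claims follow because $\sum_l l^{2\theta-4}<\infty$. ∎

Write $w=w_1-w_0$ for the Jordan decomposition. Given $R>0$, put $M=\lceil R\|w\|\rceil$. Complete $(R/M)w_i$ to a probability measure $\mu_i$ by adding mass at $0$. Then $\mu_1-\mu_0=(R/M)w$. For a mask $B$ and $i\in\{0,1\}$, define
$$A_i=B+\frac r{2K}\sum_{l=1}^M\sqrt{z_l}\,g_lh_l^T,\qquad z_l\sim\mu_i,$$
with $g_l,h_l$ Gaussian and all variables independent. The number of terms with $z_l=z\ne0$ is binomial with mean $Rw_i(z)$.

Let $\bar w$ be the symmetrization of the image of $w$ under $z\mapsto r\sqrt z/(2K)$. It is $(K,1/2)$-balanced, and $\|\bar w\|=\|w\|$. Replace the $M$ summands one at a time. Since $gh^T$ has a symmetric law and convolution contracts total variation,
$$\|\mathrm{Law}(LA_0)-\mathrm{Law}(LA_1)\|\le R\,\delta(B,\bar w).\tag{6}$$

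We use two elementary observations.

*Testing.* By taking medians, we may assume that the sketch succeeds with probability $0.99$. This changes its dimension $k\ge1$ by a constant factor. Suppose that the left side of (6) is at most $0.1$ for every $L$. Suppose also that $\|A_0\|_p\le U_0$ with probability at least $0.9$, and $\|A_1\|_p\ge U_1$ with probability at least $0.4$. Then $D\ge U_1/U_0$. Otherwise the output would be at least $U_1$ with probability at most $0.11$ under $A_0$, and at least $0.39$ under $A_1$.

*Symmetry.* If $A'$ has a symmetric law and is independent of $A''$, then $\|A'+A''\|_p\gtrsim\|A'\|_p$ with probability at least $1/2$. This follows from $2A'=(A''+A')-(A''-A')$ and the quasi-triangle inequality. We apply it conditionally on the $z_l$.

### 3.2 The lower bound in Theorem 1

Here $j=0$. Let $m_0$ be a large constant. Use the mask of Lemma 4, with
$$m=\max\{m_0,\lceil40\sqrt k\rceil\},\qquad K=\lceil6\log_2m\rceil,\qquad R=mK^p,\qquad b=R/m^5 .$$
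We show that $R\gtrsim N$. This implies $m\gtrsim N/(\log N)^p$, which is the desired bound. We may assume $R\le n$.

Since $R\|w\|\asymp m^5$, the right side of (6) is $O(1/m)$.

For $A_0$, the number of nonzero $z_l$ and the sum $\sum_l z_l^s$ both have expectation $O(R)$. We can write $A_0$ as the block diagonal matrix with blocks $m^{-1/2}W$ and the nonzero $r\sqrt{z_l}/(2K)$, multiplied on each side by a Gaussian matrix. With probability at least $0.9$, both Gaussian factors have norm $O(\sqrt n)$ and
$$\|A_0\|_p\lesssim n(m+R/K^p)^{1/p}\asymp nR^{1/p}/K.$$

For $A_1$, the number $M'$ of terms with $z_l=b$ is $\asymp m^5$ with probability at least $0.99$. We replace the sum of these $M'$ matrices $g_lh_l^T$ by $\sqrt{M'}Z$, with $Z$ a Gaussian $n\times n$ matrix.

To justify this, let $L_1,\dots,L_k$ be the rows of $L$, viewed as matrices. Given the $h_l$, the vector $M'^{-1/2}\sum_l L(g_lh_l^T)$ has law $N(0,\Sigma)$, where
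$$\Sigma_{ii'}=\frac1{M'}\sum_lh_l^TL_i^TL_{i'}h_l .$$
We have $\mathbb E\Sigma=I$, and each entry has variance at most $2/M'$. Pinsker's inequality gives $\|N(0,\Sigma)-N(0,I)\|\lesssim|\Sigma-I|$. So the replacement changes the law of the sketch by $O(k/\sqrt{M'})$ given $M'$, and by $O(m^{-1/2})$ overall.

With high probability $\|Z\|\le3\sqrt n$ and $|Z|\ge n/2$, and hence $\|Z\|_p\gtrsim n^{1/2+1/p}$. By symmetry, the modified $A_1$ satisfies
$$\|A_1\|_p\gtrsim\sqrt R\,n^{1/2+1/p}/K$$
with probability at least $0.4$. Testing gives $D\gtrsim(n/R)^{1/p-1/2}$, and so $R\gtrsim N$. ∎

### 3.3 The lower bounds in Theorem 2

We may assume that $n$ is large. Take $m$ and $B$ from Lemma 3, and put
$$K=\lceil2\log_2n\rceil,\qquad t=mK^2,\qquad a=t/n,\qquad v=na^s .$$
It suffices to show that $t\gtrsim N$. Then $m\lesssim\sqrt k\log n$ gives (a). Likewise $m\lesssim\sqrt{k+n\log n}$ gives (b), because $\beta>1/2$.

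Fix a small constant $c_0$, and then a smaller constant $a_0$. We may assume $a\le a_0$. We claim that
$$D^p\gtrsim\max\Big\{a^{-\theta(1-\theta)},\ \frac{(na^j)^{1-\theta}}v,\ \frac1v\Big\}.\tag{7}$$
The three terms equal $(n/t)^{\theta(1-\theta)}$, $(n^j/t^{j+1})^\theta$ and $n^{s-1}/t^s$. So (7) gives $t\gtrsim N_1,N_2,N_3$. The first term is largest if $v\ge1$, the second if $v<1\le na^j$, and the third if $na^j<1$.

In the rest of this proof, $p$-th powers of norms are measured in units of $(n/K)^p$. In these units $\|B\|_p^p\lesssim v$ with high probability.

*Case $na^j<1$.* Compare $B$ with $B+(r/K)gh^T$. The difference of the point masses at $r/K$ and $0$ is $(1,1/K)$-balanced. By Lemma 3, the laws of the two sketches differ by $o(1)$. By symmetry, $\|B+(r/K)gh^T\|_p^p\gtrsim1$ with probability at least $0.4$. Hence $D^p\gtrsim1/v$.

*Case $na^j\ge1$.* Put $R=v$ if $v\ge1$, and $R=c_0$ otherwise. Put $b=R/(na^j)$. Then $c_0a^\theta\le b\le\max(a^\theta,c_0)$, so Lemma 5 applies. We have $M\asymp n$, and the right side of (6) is $O(1/n)$.

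For $A_0$, the nodes $a,\dots,ja$ contribute $O(v)$ to $\sum_l z_l^s$. The nodes $z\ge1/2$ contribute $O(R)$ in expectation. If $v<1$, then with probability $1-O(c_0)$ none of the latter occurs. In either case $\|A_0\|_p^p\lesssim v$ with probability at least $0.9$.

For $A_1$, the expected number of terms with $z_l=b$ is of order $Rb^{-j-1}=n(a/b)^j$. By the choice of $c_0$ and $a_0$, this expectation exceeds a large constant and is at most $n/8$. The singular value bounds and symmetry give
$$\|A_1\|_p^p\gtrsim Rb^{s-j-1}=R^\theta(na^j)^{1-\theta}$$
with probability at least $0.4$. Thus $D^p\gtrsim R^\theta(na^j)^{1-\theta}/v$. This is (7) for both choices of $R$. ∎

## 4. Upper bounds

The sketch consists of two independent copies $Y,Y'$ of $GAH^T$, where $G,H\in\mathbb R^{t\times n}$ have i.i.d. $N(0,1/t)$ entries. It has dimension $2t^2$. We assume that $t$ exceeds a large constant. We also assume $A\ne0$, since the decoder can output $0$ when $Y=0$.

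Let $x_i=\sigma_i(A)^2$ and $S=\sum_i x_i^s=\|A\|_p^p$. For $\lambda>0$ define
$$F_d(\lambda)=\sum_i\Big(\frac{x_i}{x_i+\lambda}\Big)^d,\qquad F=F_1,\qquad e(\lambda)=\frac{\min\{F(\lambda),\sqrt{F(\lambda)}\}}{\sqrt t}.$$
These functions are nonincreasing, while $\lambda F(\lambda)$ is nondecreasing. We write $F^X$ for the function $F$ of another matrix $X$.

### 4.1 Estimating resolvent traces

**Lemma 6.** Let $A$ be any matrix with $n$ rows, and suppose that $f=F(\lambda)\le t/4$. Then
$$\mathbb E\big|F^{GA}(\lambda(1-f/t))-f\big|\lesssim e(\lambda).$$

*Proof.* Rescale so that $\lambda(1-f/t)=1$. Then $1\le\lambda\le4/3$. Put $y_i=\min(1,x_i)$ and $V=\sum_i y_i^2$. We have $\sum_i y_i\le7f/3\le7t/12$ and $V/t\lesssim e(\lambda)^2\le1$.

By rotation invariance, $GAA^TG^T=\sum_i x_ig_ig_i^T$ with independent $g_i\sim N(0,I_t/t)$. Let $R=(I+\sum_i x_ig_ig_i^T)^{-1}$. Let $R_i$ be the same inverse with the $i$-th term omitted, and put $q_i=g_i^TR_ig_i$. The Sherman–Morrison formula gives
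$$\hat f:=F^{GA}(1)=t-\operatorname{tr}R=\sum_i\frac{x_iq_i}{1+x_iq_i},$$
$$0\le\operatorname{tr}R_i-\operatorname{tr}R\le\min(1,x_iq_i).\tag{8}$$

*Moments of $q_i$.* Clearly $\mathbb Eq_i\le1$. Let $\xi$ be the projection of $g_i$ onto the orthogonal complement of $\{g_l:l\ne i,\ x_l\ge1\}$. This space has dimension at least $5t/12$. Cauchy–Schwarz gives $|\xi|^4\le q_i\,\xi^TR_i^{-1}\xi$. Averaged over the $g_l$ with $l\neq i$ and $x_l<1$, the factor $\xi^TR_i^{-1}\xi$ is at most $2|\xi|^2$. Hence $\mathbb Eq_i^{-1}\le2\mathbb E|\xi|^{-2}\lesssim1$.

*Variance.* We have $\nabla_{g_i}\hat f=2x_iR^2g_i$ and $|R^2g_i|^2\le|Rg_i|^2\le q_i/(1+x_iq_i)^2$. The Poincaré inequality gives
$$\operatorname{Var}\hat f\le\frac4t\sum_i\mathbb E\min(x_i^2q_i,\,q_i^{-1})\lesssim V/t .$$

*Bias.* Let $\mu=\mathbb E\operatorname{tr}R/t$. By (8), $|\mathbb Eq_i-\mu|\le y_i/t$. Since $\mathbb Eq_i\ge1/\mathbb Eq_i^{-1}$, we get $\mu\gtrsim1$. Given $R_i$, the variable $q_i$ has mean $\operatorname{tr}R_i/t$ and variance at most $2/t$. Together with (8) and the variance bound, this yields $\mathbb E(q_i-\mu)^2\lesssim1/t$. Now use the identity
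$$\frac{xq}{1+xq}-\frac{x\mu}{1+x\mu}=\frac{x(q-\mu)}{(1+x\mu)^2}-\frac{x^2(q-\mu)^2}{(1+x\mu)^2(1+xq)} .$$
Taking expectations and summing over $i$ gives $|t(1-\mu)-F(1/\mu)|\lesssim V/t$. The function $\mu\mapsto F(1/\mu)-t(1-\mu)$ has slope at least $t$ and vanishes at $1/\lambda$. Therefore $|\mathbb E\hat f-f|=t|\mu-1/\lambda|\lesssim V/t$. ∎

**Lemma 7.** The following estimators can be computed from $Y$ for every $\lambda>0$. Their error bounds hold whenever $F(\lambda)\le t/8$.

(a) An estimator $\tilde F(\lambda)$, nonincreasing in $\lambda$, with $\mathbb E|\tilde F(\lambda)-F(\lambda)|\lesssim e(\lambda)$.

(b) For integers $J\ge2$ and $1\le d\le J/2$, an estimator $\tilde F_d(\lambda)$ with
$$\mathbb E|\tilde F_d(\lambda)-F_d(\lambda)|\le C_1^Je(\lambda)+2^{-J}F_{J+1}(\lambda),$$
where $C_1$ is an absolute constant.

*Proof.* (a) For $z\in[0,t/4]$ let
$$\psi(z)=(1-z/t)^2\big[z-F^Y(\lambda(1-z/t)^2)\big].$$
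Then $\psi(0)\le0$. Since $\lambda F^Y(\lambda)$ is nondecreasing, $\psi'(z)\ge(1-z/t)(1-3z/t)\ge3/16$. Define
$$\tilde F(\lambda)=\max\{z\in[0,t/4]:\psi(z)\le0\}.$$
This is nonincreasing in $\lambda$. With $f=F(\lambda)$, it satisfies $|\tilde F(\lambda)-f|\le\frac{16}3|\psi(f)|$.

Put $\lambda'=\lambda(1-f/t)$ and $f_1=F^{GA}(\lambda')$. By Lemma 6, $\mathbb E|f_1-f|\lesssim e(\lambda)$, and in particular $\mathbb Ef_1\lesssim f$. If $f_1>t/4$, then $|\tilde F(\lambda)-f|\le2|f_1-f|$.

If $f_1\le t/4$, put $f_2=F^Y(\lambda'(1-f_1/t))$. The function $F^Y$ is $t$-Lipschitz in $\log\lambda$, so $|\psi(f)|\lesssim|f_2-f_1|+|f_1-f|$. Apply Lemma 6 to $(GA)^T$, conditionally on $G$. It bounds the conditional mean of $|f_2-f_1|$ by $C\min(f_1,\sqrt{f_1})/\sqrt t$. By concavity, this has expectation $O(e(\lambda))$.

(b) Put $y_i=x_i/(x_i+\lambda)$ and
$$h(z)=\frac{F(\lambda/(1-z))}{1-z}=\sum_i\frac{y_i}{1-zy_i}=\sum_{d\ge1}F_d(\lambda)z^{d-1}.$$
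Let $\gamma=1/100$. Let $h_J$ be the polynomial of degree less than $J$ that interpolates $h$ at $z_l=\gamma l/J$, $1\le l\le J$. Then
$$h(z)-h_J(z)=\sum_i\frac{y_i^{J+1}}{1-zy_i}\prod_{l=1}^J\frac{z-z_l}{1-z_ly_i}.$$
On $|z|=\gamma$ this has modulus at most $(3\gamma)^JF_{J+1}(\lambda)$. For $d\le J/2$, its coefficient of $z^{d-1}$ therefore has modulus at most $0.3^JF_{J+1}(\lambda)$.

Estimate each $h(z_l)$ using (a), interpolate these estimates, and let $\tilde F_d(\lambda)$ be the coefficient of $z^{d-1}$. On $|z|=\gamma$, the moduli of the Lagrange basis polynomials sum to at most
$$\sum_{l=1}^J\frac{(2J)^{J-1}}{(l-1)!\,(J-l)!}=\frac{(4J)^{J-1}}{(J-1)!}\le11^J .$$
By Cauchy's bound, the estimation errors contribute at most $C_1^Je(\lambda)$ in expectation. ∎

### 4.2 Extrapolation

Compute $\tilde F$ from $Y'$, and set $\lambda_0=\inf\{\lambda>0:\tilde F(\lambda)\le t/16\}$. With probability $1-O(1/t)$,
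$$F(\lambda)\le t/8\ \text{ for all }\lambda>\lambda_0,\qquad\text{and}\qquad F(\lambda_0)\ge t/32\ \text{ if }\lambda_0>0.\tag{9}$$
To see this, apply Lemma 7(a), Markov's inequality and monotonicity at the points where $F=t/8$ and $F=t/32$. If the first point does not exist, the first assertion is automatic. If the second does not exist, then $\Pr(\lambda_0>\lambda)=O(1/t)$ uniformly in $\lambda>0$, so $\lambda_0=0$ with probability $1-O(1/t)$.

From now on we condition on a $Y'$ satisfying (9), and take expectations over $Y$.

**Lemma 8.** Let $0<\eta<1$ and $J\ge J_0(\eta)$. There is a deterministic $\zeta\le\min(1/2,C_\eta/J^2)$ with the following property. Put $\lambda_1=\zeta\lambda_0$. For all positive $\lambda\ge\lambda_1$ and $1\le d\le j+1$, there is an estimator $\hat F_d(\lambda)\ge0$ with
$$\mathbb E|\hat F_d(\lambda)-F_d(\lambda)|\lesssim\eta F_d(\lambda)+C_2^Je(\lambda),\qquad C_2=2C_1 .$$

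*Proof.* Taking positive parts only reduces errors, so we may ignore the sign. For $\lambda\ge\lambda_0$, use Lemma 7(b).

Put $K=\lfloor J/(8(j+1))\rfloor$ and $\zeta=(\log(2/\eta)/(2K))^2$. With $T_K$ the Chebyshev polynomial, let
$$P(v)=T_K\Big(\frac{1+\zeta-2v}{1-\zeta}\Big)\Big/T_K\Big(\frac{1+\zeta}{1-\zeta}\Big).$$
Then $P(0)=1$, and $|P|\le2e^{-2K\sqrt\zeta}=\eta$ on $[\zeta,1]$.

Let $\lambda=u\lambda_0$ with $\zeta\le u<1$. If $y=x/(x+\lambda_0)$, then $x/(x+\lambda)=y/v$, where $v=u+(1-u)y\in[\zeta,1]$. So
$$Q(y)=y\,(1-P(v))/v$$
is a polynomial in $y$ that approximates $x/(x+\lambda)$ with relative error at most $\eta$. It has degree at most $K$, and $Q(0)=0$.

Write $Q^d=\sum_{1\le l\le J/8}c_ly^l$. By Bernstein's growth inequality, a polynomial of degree $\ell$ that is bounded by $1$ on $[0,1]$ is bounded by $7^\ell$ on the unit circle. The moduli of its coefficients then sum to at most $14^\ell$. Hence $\sum_l|c_l|\lesssim2^{J/2}$.

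The estimator $\sum_lc_l\tilde F_l(\lambda_0)$ therefore has expected error
$$\lesssim\eta F_d(\lambda)+C_2^Je(\lambda_0)+2^{-J/2}F_{J+1}(\lambda_0).$$
Finally, $e(\lambda_0)\le e(\lambda)$, $F_{J+1}(\lambda_0)\le F_d(\lambda)$ and $2^{-J/2}\le\eta$. ∎

By scaling, there is a constant $c_s>0$ such that $S=c_s\int_0^\infty F_{j+1}(\lambda)\lambda^{s-1}d\lambda$. The part that we can estimate is
$$\Phi=c_s\int_{\lambda_1}^\infty F_{j+1}(\lambda)\lambda^{s-1}\,d\lambda\le S .$$
Integrating over $[\lambda,2\lambda]$ shows that
$$\Phi\gtrsim\lambda^sF_{j+1}(\lambda)\qquad\text{for all positive }\lambda\ge\lambda_1.\tag{10}$$
Below, implied constants do not depend on $\eta$. Constants that do are written $C_\eta$.

### 4.3 The upper bound in Theorem 1

Here $j=0$. Take $J=\lfloor c\log t\rfloor$, with $c$ small enough that $C_2^J\le t^{1/4}$. Let
$$\hat\Phi=c_s\int_{\lambda_1}^\infty\hat F_1(\lambda)\lambda^{s-1}\,d\lambda.$$
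Since $e\le F/\sqrt t$, Lemma 8 gives $\mathbb E|\hat\Phi-\Phi|\lesssim\eta\Phi$ for $t\ge t_0(\eta)$.

If $\lambda_0=0$, then $\Phi=S$. Otherwise $F(\lambda)\le\min\{n,\lambda_1F(\lambda_1)/\lambda\}$ for $\lambda\le\lambda_1$. Integrating gives
$$S-\Phi\lesssim n^{1-s}(\lambda_1F(\lambda_1))^s.$$
By (9), and by (10) at both $\lambda_1$ and $\lambda_0$,
$$\Phi\gtrsim(\lambda_1^sF(\lambda_1))^s(\lambda_0^st)^{1-s}.$$
Hence $S-\Phi\lesssim(n\zeta^s/t)^{1-s}\,\Phi$.

Choose $t=\max\{t_0(\eta),\lceil C'N/(\log N)^p\rceil\}$. Then $J\gtrsim\log N$, so $\zeta^s\le C_\eta(\log N)^{-p}$. Also $(n/N)^{1-s}\le D^p$. For $C'$ large in terms of $\eta$, we get
$$\Phi\le S\le(1+\eta D^p)\Phi .$$
By Markov's inequality, with probability at least $0.9$ a fixed multiple of $\hat\Phi$ approximates $S$ within a factor $(1+O(\eta))(1+\eta D^p)$. Since $D\ge1+\varepsilon$, this factor is at most $D^p$ for a small constant $\eta$. The decoder outputs the $p$-th root. ∎

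### 4.4 The upper bounds in Theorem 2

Now $j\ge1$. Define
$$\lambda_2=|A|^2/t,\qquad\kappa=(2C_2)^{pJ},$$
$$T=\Phi+n^{1-s}|A|^p+\kappa\lambda_2^s,\qquad T'=T+\lambda_1^sF_j(\lambda_1).$$
The last term is read as $0$ if $\lambda_1=0$. Since $F(\lambda)\le t\lambda_2/\lambda$, we have
$$\lambda_0\le32\lambda_2\lesssim T^{1/s},\qquad C_2^Je(\lambda)\le2^{-J}T^{1/p}\lambda^{-1/2}.\tag{11}$$

**Estimating $\Phi$, $T$ and $T'$.** With probability at least $0.99$,
$$\|A\|^2\lesssim\|Y'\|^2\lesssim\|A\|^2+\lambda_2 .$$
The lower bound follows by testing on a top singular vector for each of the two multiplications. The upper bound follows from two applications of Chevet's inequality $\mathbb E\|GX\|\le\|X\|+|X|/\sqrt t$. We include this event in the conditioning on $Y'$.

Set
$$\Lambda=\eta^{-1/(1-\theta)}(\|Y'\|^2+\lambda_0),\qquad\hat\Phi=c_s\int_{\lambda_1}^\Lambda\hat F_{j+1}(\lambda)\lambda^{s-1}\,d\lambda .$$
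Applying (10) at $\lambda=\|A\|^2+\lambda_0$ gives
$$\Phi\gtrsim(\|A\|^2+\lambda_0)^{\theta-1}\sum_i x_i^{j+1}.$$
This has two consequences. First, the part of $\Phi$ beyond $\Lambda$ is $\lesssim\Lambda^{\theta-1}\sum_i x_i^{j+1}\lesssim\eta\Phi$. Second, $\|A\|^2\lesssim\Phi^{1/s}+\lambda_0$, and so $\Lambda\le C_\eta T^{1/s}$.

Enlarge $J_0(\eta)$ if necessary. Lemma 8 and (11) then give
$$\mathbb E|\hat\Phi-\Phi|\lesssim\eta\Phi+2^{-J}T^{1/p}\Lambda^{s-1/2}\lesssim\eta T.\tag{12}$$
In the same way, $\lambda_1^s\hat F_j(\lambda_1)$ has expected error $O(\eta T')$. The quantity $|Y|^2$ is an unbiased estimator of $|A|^2$ with relative variance $O(1/t)$. So for small $\eta$ we can estimate both $T$ and $T'$ within a factor $2$, with probability at least $0.9$.

**Comparison with $S$.** Put $\rho=n\zeta/t$ and $\chi=\kappa n^{s-1}/t^s$. The power mean inequality and (11) give
$$T\le(2+\chi)S,\qquad\lambda_1\lesssim\rho\,(S/n)^{1/s},\qquad\lambda_1^sF_j(\lambda_1)\le\lambda_1^\theta\sum_i x_i^j\lesssim\rho^\theta S .$$
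Moreover,
$$S-\Phi\lesssim\sum_i\min(x_i,\lambda_1)^s\le n\lambda_1^s\lesssim\rho^sS.\tag{13}$$
By Hölder's inequality and (10), the sum in (13) is also
$$\lesssim\big(\lambda_1^sF_j(\lambda_1)\big)^{1-\theta}\big(\lambda_1^sF_{j+1}(\lambda_1)\big)^\theta\lesssim T'^{\,1-\theta}T^\theta.$$
Since $\Phi\le T\le T'$, we conclude that
$$S\lesssim T'^{\,1-\theta}T^\theta\lesssim(1+\chi+\rho^\theta)^{1-\theta}(1+\chi)^\theta S .$$
We can therefore approximate $S$ within the factor
$$C_3\big(1+\rho^{\theta(1-\theta)}+\rho^{\theta(1-\theta)}\chi^\theta+\chi\big),\tag{14}$$
where $C_3$ depends only on $p$. Define $D_0$ by $D_0^p=4C_3$.

**Part (a).** If $D<D_0$, then $N\gtrsim n$ and we simply store $A$. Otherwise take $\eta$ and $J$ constant, and $t=\lceil C'N\rceil$. The last three terms in (14) are at most constant multiples of
$$(n/t)^{\theta(1-\theta)},\qquad(n^j/t^{j+1})^\theta,\qquad n^{s-1}/t^s .$$
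By the definitions of $N_1,N_2,N_3$, each term is at most $D^p/(4C_3)$ when $C'$ is large. So (14) is at most $D^p$.

**Part (b).** We may assume that $n$ is large. Take $t=\lceil C'N_1/\log^2n\rceil$ and $J=\lfloor c\log n\rfloor$. Since $\beta>1-1/s$, a small enough $c$ ensures that $\chi\le1$. Also
$$\rho\le\frac{C_\eta n}{C'N_1}=\frac{C_\eta}{C'}\,D^{\frac p{\theta(1-\theta)}}.$$
If $D\ge D_0$, then (14) is at most $D^p$ for large $C'$.

If $D<D_0$, then (12) and (13) give $\mathbb E|\hat\Phi-S|\lesssim(\eta+\rho^s)S$. Choose $\eta$ small and then $C'$ large. With probability at least $0.9$, a fixed multiple of $\hat\Phi$ then approximates $S$ within a factor $(1+\varepsilon)^p$.

In every case the overall success probability exceeds $2/3$. This completes the proofs of Theorems 1 and 2. ∎
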